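\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\L{\mathcal{L}}
\def\T{\mathcal{T}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\Y{\mathcal{Y}}
\def\H{\mathcal{H}}
\def\f{\mathbf{f}}
\def\v{\mathbf{v}}
\def\w{\mathbf{w}}
\def\p{\mathbf{p}}
\def\c{\mathbf{c}}
\def\dd{\mathfrak{d}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\He}{He}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title[The quadratic bilinear Hilbert--Carleson operator]{On the boundedness of the bilinear Hilbert--Carleson operator in the quadratic resonant case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benea, Bernicot, Lie and Vitturi proved $L^p$ bounds for the operator
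$\sup_\lambda|\int f(x-t)g(x+t)e^{i\lambda t^a}\,dt/t|$ for all $a>0$ except the resonant values $a=1,2$. We treat $a=2$, where the operator is invariant under cubic modulations. We show that it maps $L^p\times L^p$ to $L^{p/2}$ for every $2\le p<\infty$, and that it is bounded on an open set of exponents containing these. As in Lie's work on lacunary Fourier series, the proof combines a mass decomposition of the tiles with a second decomposition that depends on the functions. The latter records the scales at which the cubic structure of the pair $(f,g)$ changes.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lie12}, Lie studied lacunary Fourier series near $L^1$ by sorting tiles twice, once by mass and once by the behavior of the input function. We use a sorting of the same general kind for the \emph{bilinear Hilbert--Carleson operators}
$$BC^a(f,g)(x):=\sup_{\lambda\in\R}\Big|\,\mathrm{p.v.}\!\int f(x-t)\,g(x+t)\,e(\lambda t^a)\,\frac{dt}{t}\Big|,\qquad e(x):=e^{2\pi ix}.$$

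Two lines of work meet in this definition. The first starts with the theorem of Carleson \cite{Car} and its proof by Fefferman \cite{Fef}. Stein \cite{St} bounded the maximal Hilbert transform with modulations $e(\lambda t^2)$, Stein and Wainger \cite{SW} treated polynomial phases with no linear term, and Lie \cite{Lie09,Lie20} treated all polynomial phases. The behavior of Stein's operator near $L^1$ was recently studied in \cite{FKL}. The second line concerns the bilinear Hilbert transform, which is the case $\lambda=0$. It was bounded by Lacey and Thiele \cite{LT1,LT2}, and its maximal truncations by Lacey \cite{La}.

Benea, Bernicot, Lie and Vitturi \cite{BBLV} introduced $BC^a$. For $a\in(0,\infty)\setminus\{1,2\}$ they proved that it maps $L^p\times L^q$ to $L^r$ when $1<p,q\le\infty$, $\frac1r=\frac1p+\frac1q$ and $\frac23<r<\infty$. Their method rests on an estimate that decays as the phase oscillates faster. For $a=2$ there is no such decay. Indeed, every real polynomial $Q$ of degree at most three satisfies
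\begin{equation}\label{cubic}
Q(x-t)+Q(x+t)=2Q(x)+Q''(x)\,t^2,
\end{equation}
so that $BC^2(e(Q)f,e(Q)g)=BC^2(f,g)$. This leaves the following question.

\medskip
\noindent\textbf{Problem.} \textit{Does $BC^2$ satisfy any estimate $L^p\times L^q\to L^r$?}
\medskip

Related operators of hybrid type are studied in \cite{BBL,Lie26}, and bounds for the triangular and trilinear Hilbert transforms appear in the preprints \cite{O1,O2}. We know of no earlier bound for $BC^2$. We answer the question for the larger operator
$$BC_*(f,g)(x):=\sup_{\lambda\in\R}\ \sup_{0<\epsilon<R}\Big|\int_{\epsilon<|t|<R} f(x-t)\,g(x+t)\,e(\lambda t^2)\,\frac{dt}{t}\Big|.$$

\medskip
\noindent\textbf{Main Theorem.} \textit{There is an absolute constant $\epsilon_0>0$ such that
\begin{equation}\label{main}
\|BC_*(f,g)\|_r\le C_{p,q}\,\|f\|_p\,\|g\|_q
\end{equation}
whenever
\begin{equation}\label{range}
0<\frac1r=\frac1p+\frac1q<1+\epsilon_0,\qquad\Big|\frac1p-\frac1q\Big|<\frac{\epsilon_0}{r}.
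\end{equation}
In particular:}

\textit{i) $BC^2$ maps $L^p\times L^p$ to $L^{p/2}$ for all $2\le p<\infty$, and so $L^2\times L^2$ to $L^1$.}

\textit{ii) If $f\in L^p$ and $g\in L^q$ with $p,q$ as in \eqref{range}, then for almost every $x$ the truncated integrals converge as $\epsilon\to0$ and $R\to\infty$, uniformly in $\lambda\in\R$.}
\medskip

We do not obtain the whole range of exponents of \cite{BBLV}, and we do not treat $a=1$. Section 5 discusses these points and the origin of the ideas used.

\section{Discretization of the operator}

We write $\langle w\rangle_J$ for the average of $w$ over $J$, $M$ for the Hardy--Littlewood maximal operator, and $S^p$ for the Schatten classes. The letter $Q$ always denotes a real polynomial of degree at most three. Let $H_*(f,g)$ be defined as $BC_*(f,g)$ but with $\lambda=0$, and let
$$\M(f,g)(x):=\sup_{\rho>0}\frac1{2\rho}\int_{-\rho}^{\rho}|f(x-t)g(x+t)|\,dt .$$
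We use three known results.

\smallskip
(A) (\cite[Section 2]{SW}.) Let $P$ be a real polynomial of degree at most $d\le 3$, and let $\|P\|$ be the largest modulus of its nonconstant coefficients. For every interval $J\subseteq[-1,1]$,
$$\Big|\int_Je(P)\Psi\Big|\lesssim\|P\|^{-1/d}\|\Psi\|_{C^1},\qquad|\{x\in J:|P'(x)|\le\theta\|P\|\}|\lesssim\theta^{1/2}.$$

(B) (\cite{La}.) The operators $H_*$ and $\M$ map $L^p\times L^q$ to $L^r$ if $1<p,q<\infty$ and $\frac1r=\frac1p+\frac1q<\frac32$.

\smallskip
(C) (\cite{GLLZ}.) A bilinear operator of restricted weak type $(p,q,r)$, with $\frac1r=\frac1p+\frac1q$, for all $(\frac1p,\frac1q)$ in an open subset of $(0,1)^2$ is of strong type on that set.
\smallskip

It suffices to prove \eqref{main} for bounded, compactly supported $f,g$. We make the following reductions.

\begin{itemize}
\item Let $\gamma_s(t)=(2\pi s)^{-1/2}e^{-t^2/2s}$ and $s_k=4^{-k}$. Put
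$$\psi_k(t):=c_0\int_{s_{k+1}}^{s_k}s^{1/2}\,\gamma'''_{3s/2}(t)\,ds=2^k\psi_0(2^kt).$$
The function $\psi_0$ is odd and Schwartz. Since $\int_0^\infty\gamma_1'''\ne0$, we can choose $c_0$ so that $\sum_{k\in\Z}\psi_k(t)=1/t$. Set
$$T_k^\lambda(f,g)(x):=\int f(x-t)g(x+t)e(\lambda t^2)\psi_k(t)\,dt .$$

\item A sharp truncation differs from a sum of consecutive $T_k^\lambda$ by $O(\M(f,g))$. By (B) and monotone convergence, it suffices to bound
$$T(f,g)(x):=\sum_{k\in K(x)}T_k^{\lambda(x)}(f,g)(x).$$
Here $\lambda(\cdot)$ is a measurable function with finitely many values, and $K(x)$ is a measurably chosen interval of integers inside a fixed finite range $[k_-,k_+]$. No constant will depend on these choices.

\item A \emph{line} is an affine function $\ell:\R\to\R$. If $Q''=-\ell$, then \eqref{cubic} gives
\begin{equation}\label{gauge}
T_k^{\ell(x)}(f,g)(x)=e(2Q(x))\;T_k^0\big(e(-Q)f,\,e(-Q)g\big)(x).
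\end{equation}

\item A \emph{tile} $[I,\ell]$ consists of an interval $I$ and a line $\ell$. A point $x\in I$ \emph{belongs} to it if $|\lambda(x)-\ell(x)|\le|I|^{-2}$. For $A\subseteq I$ put
$$\mass_I(A):=\sup_\ell\frac{|\{x\in A:\ x\text{ belongs to }[I,\ell]\}|}{|I|}.$$

\item Put $d_I(\ell,\ell'):=|I|^2\sup_I|\ell-\ell'|$. For $I'\subseteq I$ we have
\begin{equation}\label{dist}
(|I'|/|I|)^3\,d_I\lesssim d_{I'}\le(|I'|/|I|)^2\,d_I .
\end{equation}
\end{itemize}

We write $I_k(x)$ for the dyadic interval of length $2^{-k}$ containing $x$.

\section{Discretization of the family of tiles}

Fix a bounded measurable set $E$ with $\frac12<|E|\le1$. The first two decompositions below sort the pairs $(x,k)$ using the function $\lambda(\cdot)$. The third depends on $\f:=(f,g)$.

\subsection{The mass decomposition}

For each $n\ge1$ we run the following selection. Go through the dyadic intervals $I$ meeting $E$, with lengths from $2^{-k_-}$ down to $2^{-k_+}$. A point of $E\cap I$ is \emph{captured at $I$} if it belongs to $[I,\ell]$ for a line $\ell$ already selected at $I$ or at an ancestor of $I$. As long as some tile $[I,\ell]$ contains uncaptured points of measure at least $2^{-n}|I|$, select $\ell$ and call $I_\ell:=I$ its \emph{top}.

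A captured point stays captured at smaller intervals. Hence the family $\L_n$ of selected lines satisfies
\begin{equation}\label{pack}
\sum_{\ell\in\L_n}|I_\ell|\le2^n .
\end{equation}
Let $k_n(x)$ be the first $k$ such that $x$ is captured at $I_k(x)$, and put $k_n(x)=k_++1$ if there is none. Define $\bar k_0=k_++1$, $\bar k_n=\min(k_1,\dots,k_n)$, and
$$K_n(x):=K(x)\cap[\bar k_n(x),\bar k_{n-1}(x)),\qquad T_n(f,g)(x):=\sum_{k\in K_n(x)}T_k^{\lambda(x)}(f,g)(x).$$
Since $\lambda(\cdot)$ has finitely many values, $|\{x\in E:k_n(x)>k_-\}|\to0$. Therefore $T=\sum_nT_n$ almost everywhere on $E$.

If $k\in K_n(x)$, then $k\ge k_n(x)$, and for $n\ge2$ also $k<k_{n-1}(x)$. Consequently
\begin{equation}\label{mass}
\mass_I\{x\in E\cap I:\ k\in K_n(x)\}\le2^{1-n}\qquad(I\text{ dyadic},\ |I|=2^{-k}).
\end{equation}
By \eqref{pack}, the set
$$\Omega:=\bigcup_{n\ge1}\Big\{\sum_{\ell\in\L_n}\one_{9I_\ell}>100\cdot8^n\Big\}$$
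has measure at most $3/100$.

Until the end of Section 4.1 we fix $n$, put $\mu:=2^{-n}$, and assume
\begin{equation}\label{hyp}
\|f\|_2,\|g\|_2\le1,\qquad E'\subseteq E\setminus\Omega,\qquad M(|\f|^2)\le100\ \text{ on }E'.
\end{equation}
In particular $\M(f,g)\lesssim1$ on $E'$. A \emph{site} is a pair $(x,k)$ with $x\in E'$ and $k\in K_n(x)$. We denote by $\ell^x\in\L_n$ a measurably chosen line that captures $x$ at scale $k_n(x)$.

\subsection{The separated trees}

Put $\Delta:=\mu^{-150}$ and $N:=100n$. For a dyadic interval $I$ meeting $E'$, let $\L(I):=\{\ell\in\L_n:I_\ell\supseteq I\}$. This family has at most $100\mu^{-3}$ elements. For $\ell\in\L(I)$ put
$$\B(I,\ell,\rho):=\{\ell'\in\L(I):\ d_I(\ell,\ell')\le\rho\}.$$
These sets grow as $I$ shrinks. Call $(I,\ell)$, with $|I|\ge2^{-k_+}$, \emph{$j$-good} if
$$2^j\le\#\B(I,\ell,\mu)\le\#\B(I,\ell,\Delta)<2^{j+1}.$$
Only $O(n)$ values of $j$ occur.

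Fix $j$ and go through the $j$-good pairs in order of decreasing $|I|$. Declare $(I,\ell)$ a \emph{root} unless an earlier root $(I',\ell')$ satisfies
\begin{equation}\label{near}
I'\supseteq I,\qquad d_I(\ell,\ell')\le\Delta/2 .
\end{equation}
\emph{For every $j$-good pair $(I,\ell)$ there is exactly one root satisfying \eqref{near}, and for this root $d_I(\ell,\ell')\le2\mu$.}

Existence is clear. If a root satisfies \eqref{near}, then $\B(I',\ell',\mu)$ and $\B(I,\ell,\mu)$ are subsets of $\B(I,\ell,\Delta)$, each with more than half of its elements. They intersect, so $d_I(\ell,\ell')\le2\mu$. If two roots satisfied \eqref{near}, their $\mu$-balls would intersect for the same reason, and the later one would not be a root.

With each root $(I_\T,\ell_\T)$ we associate a \emph{tree $\T$ of class $j$}. It consists of the sites $(x,k)$ such that $(I_k(x),\ell^x)$ is $j$-good with this root, and
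\begin{equation}\label{trim}
k\ge k_n(x)+N,\qquad\dist(x,\partial I_\T)\ge2^{-k}/\mu .
\end{equation}
Empty trees are discarded. Put
$$K_\T(x):=\{k:(x,k)\in\T\},\qquad E_\T:=\{x:K_\T(x)\neq\emptyset\},$$
and call the intervals $I_k(x)$, $(x,k)\in\T$, the \emph{intervals of $\T$}. Sites lying in no tree are \emph{residual}. For dyadic $I$ of length $2^{-k}$, let $E_I$ be the set of $x\in I$ such that $(x,k)$ is a residual site.

\begin{lemma}\label{struct}
The trees of a fixed class have the following properties.
\begin{enumerate}
\item[(a)] $\sum_\T|I_\T|\le\mu^{-1}$, and each $I_\T$ lies in $O(\mu^{-3})$ of the intervals $I_{\T'}$.
\item[(b)] The sets $E_\T$ are disjoint, and each $K_\T(x)$ is an interval. If $(x,k)\in\T$, then $|\lambda(x)-\ell_\T(x)|\le3\mu4^k$.
\item[(c)] Let $\T\ne\T'$ and $I\subseteq I_{\T'}$. If $I=I_\T$ or $I$ is an interval of $\T$, then $d_I(\ell_\T,\ell_{\T'})\ge\Delta/4$.
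\end{enumerate}
Moreover, $\sum_I|E_I|\lesssim n^2$.
\end{lemma}

\begin{proof}
Roots with the same line $\ell$ have disjoint intervals inside $I_\ell$. This and \eqref{pack} give (a).

For fixed $x$, each condition defining $j$-goodness, and each condition in \eqref{trim}, is monotone in $k$. By uniqueness, the root does not change as $k$ increases. Also $|\lambda(x)-\ell^x(x)|\le4^{k_n(x)}\le\mu4^k$ on a tree. This gives (b). Part (c) follows from the uniqueness of the root.

For each $x$, the first condition in \eqref{trim} excludes at most $N$ scales. Next, the function $b(k):=\lfloor\log_2\#\B(I_k(x),\ell^x,\mu)\rfloor$ is nondecreasing and $O(n)$. If $(I_k(x),\ell^x)$ is good for no $j$, then $b(k+N)>b(k)$ by \eqref{dist}. This happens for $O(Nn)$ scales.

Finally, consider the sites with a given root that fail only the second condition in \eqref{trim}. They satisfy the inequality in (b), so by \eqref{mass} they occupy a proportion $O(\mu)$ of each dyadic interval of length $2^{-k}$. Their total measure is therefore
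$$\lesssim\mu\sum_{2^{-k}\le|I_\T|}\min(|I_\T|,2^{-k}/\mu)\lesssim\mu n|I_\T|.$$
Summing over the roots and the classes gives $O(n^2)$.
\end{proof}

\subsection{The $\f$-adapted decomposition}

This decomposition has one part for the residual sites and one for the trees.

For an interval $J$ and $\v\in L^2(J;\C^2)$ define
$$\|\v\|_{U(J)}:=\sup_Q|\langle\v\,e(-Q)\rangle_J|,\qquad
\delta_\tau(J):=\inf\big\{\langle|\f-\v|^2\rangle_J:\ \|\v\|_{U(J)}\le\tau\big\}.$$
Let $\sigma\le\frac12$ be a power of two. Let $J'$ run over the partition of $J$ into equal intervals of length $\sigma^{50}|J|$. The \emph{defect} of $J$ is
$$\dd_\sigma(J):=\int_\sigma^{1/\sigma}\Big(\sum_{J'}\frac{|J'|}{|J|}\,\delta_\tau(J')-\delta_\tau(J)\Big)\frac{d\tau}{\tau}.$$
If $\|\v\|_U\le\tau$ on both halves of $J$, then $\|\v\|_{U(J)}\le\tau$. So, in any dyadic grid, $\sum_{|J|=2^{-k}}|J|\delta_\tau(J)$ increases with $k$. It is also at most $\|\f\|_2^2$. Telescoping shows that $\dd_\sigma\ge0$ and
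\begin{equation}\label{defect}
\sum_J|J|\,\dd_\sigma(J)\lesssim\log^2(1/\sigma).
\end{equation}

Now fix a tree $\T$, choose $Q_\T$ with $Q_\T''=-\ell_\T$, and put
$$\f_\T=(f_\T,g_\T):=\one_{I_\T}e(-Q_\T)\f,\qquad
\varrho(y):=\min_{I\text{ interval of }\T}\big(|I|+\dist(y,I)\big).$$
The function $\varrho$ is positive and $1$-Lipschitz. Let $\mathcal J_\T$ be the partition of $I_\T$ into maximal dyadic intervals $J$ with $|J|\le\inf_J\varrho$. Then $\varrho\le4|J|$ on each $J\in\mathcal J_\T$, so $9J$ contains an interval of $\T$. In particular $\langle|\f|^2\rangle_J\lesssim1$.

Expand $\f_\T$ on each $J\in\mathcal J_\T$ in the Fourier basis $e(my/|J|)$, $m\in\Z$. Write
$$\f_\T=\f_\T^\sharp+\f_\T^\flat,$$
where $\f^\sharp_\T$ keeps the coefficients of modulus at least $\mu^{10}$. On each $J$, the coefficients of $\f_\T^\sharp$ have $\ell^1$ norm $O(\mu^{-10})$, and those of $\f_\T^\flat$ have $\ell^4$ norm $O(\mu^5)$. H\"older's inequality then gives
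\begin{equation}\label{flat}
\big\|\widehat{\one_J\f^\flat_\T}\big\|_\infty\lesssim\mu^5|J|.
\end{equation}
An interval $[\xi-\rho,\xi+\rho]$ with $\rho\ge\varrho(\xi)$ meets $E'$, and it meets only those $J\in\mathcal J_\T$ with $|J|\le2\rho$. Hence
\begin{equation}\label{avg}
\big\langle|\f_\T|^2+|\f_\T^\sharp|^2+|\f_\T^\flat|^2\big\rangle_{[\xi-\rho,\xi+\rho]}\lesssim1\qquad(\rho\ge\varrho(\xi)).
\end{equation}

\section{The proof of the Main Theorem}

We first prove an estimate for square integrable functions that decays with the mass. We then deduce the general case.

\subsection{The case $f,g\in L^2$}

\begin{theorem}\label{L2}
There is an absolute constant $c\in(0,1)$ such that, under \eqref{hyp},
$$\int_{E'}|T_n(f,g)|\lesssim2^{-cn}.$$
\end{theorem}

The theorem follows from three propositions.

\begin{proposition}\label{res}
The residual sites satisfy
$$\sum_k\sum_{|I|=2^{-k}}\int_{E_I}|T_k^{\lambda(x)}(f,g)(x)|\,dx\lesssim n^2\mu^{1/200}.$$
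\end{proposition}

\begin{proposition}\label{tree}
Every tree $\T$ satisfies
$$\int_{E_\T}\Big|\sum_{k\in K_\T(x)}T_k^{\lambda(x)}(f,g)(x)\Big|\,dx\lesssim\mu^{1/4}\big(n\|\f^\sharp_\T\|_2^2+\mu^2|I_\T|+|E_\T|\big).$$
\end{proposition}

\begin{proposition}\label{bessel}
The trees of a fixed class satisfy $\sum_\T\|\f_\T^\sharp\|_2^2\lesssim1$.
\end{proposition}

Indeed, by Lemma \ref{struct} and Propositions \ref{tree} and \ref{bessel}, each of the $O(n)$ classes contributes $O(n\mu^{1/4})$. Proposition \ref{res} covers the remaining sites.

We begin with three single-scale lemmas. In them $\Psi$ is an odd function supported in $[-1,1]$ with $\|\Psi\|_{C^1}\le1$, and $T_\Psi^\lambda$ is defined as $T_k^\lambda$ with $\Psi$ in place of $\psi_k$. The functions $f,g$ and $\lambda(\cdot)$ are arbitrary, and $U:=U([0,1])$.

\begin{lemma}\label{low}
If $A\subseteq[0,1]$ and $\mass_{[0,1]}(A)\le\theta\le1$, then
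$$\int_A|T_\Psi^{\lambda(x)}(f,g)(x)|\,dx\lesssim\theta^{1/16}\|f\|_2\|g\|_2 .$$
\end{lemma}

\begin{proof}
By duality we must bound the operator whose kernel at $(x-t,x+t)$ is $h(x)e(\lambda(x)t^2)\Psi(t)$, where $|h|\le\one_A$. We estimate the fourth power of its $S^4$ norm. This is an integral over the four points
$$(x,t),\quad(x+a,t-a),\quad(x+a+b,t-a+b),\quad(x+b,t+b).$$
Denote the values of $\lambda(\cdot)$ there by $\lambda_0,\lambda_a,\lambda_{ab},\lambda_b$. The phase is
$$\lambda_0t^2-\lambda_a(t-a)^2+\lambda_{ab}(t-a+b)^2-\lambda_b(t+b)^2=\alpha_2t^2+2\alpha_1t+\alpha_0,$$
and direct computation gives
$$\alpha_1-(b-a)\alpha_2=b(\lambda_a-\lambda_0)-a(\lambda_b-\lambda_0)=a\big(\ell(x+b)-\lambda(x+b)\big).$$
Here $\ell$ is the line through $(x,\lambda_0)$ and $(x+a,\lambda_a)$.

By (A), the $t$-integral is $O(\theta^{1/4})$ unless $|\lambda(x+b)-\ell(x+b)|\le\theta^{-1/2}/|a|$. For fixed $x$ and $a$, the $b$ with $x+b\in A$ that satisfy this inequality have measure $O(\min(1,\theta^{1/2}/|a|))$. The integral of this bound over $|a|\le1$ is $O(\theta^{1/4})$. So the $S^4$ norm is $O(\theta^{1/16})$.
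\end{proof}

\begin{lemma}\label{unif}
Let $f,g$ be supported in $[0,1]$, with $\|f\|_2,\|g\|_2\lesssim1$. If $\|f\|_U\lesssim\sigma$ or $\|g\|_U\lesssim\sigma$, where $\sigma\le1$, then
$$\int_0^1\sup_\lambda|T^\lambda_\Psi(f,g)|\lesssim\sigma^{1/17}.$$
\end{lemma}

\begin{proof}
By symmetry assume $\|f\|_U\lesssim\sigma$. Linearize the supremum and put $\theta=\sigma^{16/17}$. After removing the points of at most $1/\theta$ tiles $[[0,1],\ell]$, we are left with a set of mass at most $\theta$. By Lemma \ref{low} it contributes $O(\theta^{1/16})$.

On one tile, expand $e((\lambda(x)-\ell(x))t^2)$ in a power series and use \eqref{gauge}. Expanding the kernel in its Fourier integral gives
$$\|T^0_{t^{2m}\Psi}(\tilde f,\tilde g)\|_2\lesssim\|\widehat{t^{2m}\Psi}\|_1\,\|\widehat{\tilde f}\|_\infty\|\tilde g\|_2,$$
and $\|\widehat{t^{2m}\Psi}\|_1\lesssim m+1$. With $\tilde f=e(-Q)f$ and $\tilde g=e(-Q)g$, each tile therefore contributes $O(\sigma)$. The total is $O(\theta^{1/16}+\sigma/\theta)$.
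\end{proof}

The next lemma is the main step. It says that a small defect makes the single-scale operator small for all $\lambda$ at once, apart from an error that is very small in $L^1$.

\begin{lemma}\label{stable}
Let $J=[0,1]$ and $\langle|\f|^2\rangle_J\lesssim1$. There is a function $\mathcal R\ge0$ with $\int_J\mathcal R\lesssim\sigma^{1/17}$ such that, whenever $x+\operatorname{supp}\Psi\subseteq J$,
$$\sup_\lambda|T_\Psi^\lambda(f,g)(x)|\lesssim\dd_\sigma(J)^{1/2}+\mathcal R(x).$$
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is small. Norms and inner products are those of $L^2(J;\C^2)$. We identify cubics modulo constants with $\R^3$, normed as in (A).

\emph{Step 1: approximation by cubic phases.} Choose a finite sum $\sum_a\c_ae(Q_a)$, with $\c_a\in\C^2$, that minimizes
$$\Big\|\f-\sum_a\c_ae(Q_a)\Big\|^2+2\sigma^2\sum_a|\c_a|$$
up to an error $\sigma^4$. Let $\v:=\f-\sum_a\c_ae(Q_a)$. Comparison with the empty sum gives $\|\v\|\lesssim1$ and $\sum|\c_a|\lesssim\sigma^{-2}$. Also $\|\v\|_U\le2\sigma^2$, since otherwise adding one term would lower the functional by more than $\sigma^4$.

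Let $\w=\sum\theta_a\c_ae(Q_a)$ with $0\le\theta_a\le1$. Replacing $\c_a$ by $(1-\sigma^2\theta_a)\c_a$ shows that $\|\v+\sigma^2\w\|^2\ge\|\v\|^2-\sigma^4$. Hence
\begin{equation}\label{kkt}
2\operatorname{Re}(\v,\w)\ge-\sigma^2(1+\|\w\|^2).
\end{equation}

\emph{Step 2: clusters.} Partition $\R^3$ by a grid of cubes of side $\sigma^{-40}$. Let $\p_0$ be the sum of the terms for which $Q_a$ is within $\sigma^{-36}$ of the boundary of its cube. By averaging over translates of the grid, we may assume that these terms have $\sum|\c_a|\lesssim\sigma^2$.

For each cube $\alpha$, let $\p_\alpha$ be the sum of the remaining terms with $Q_a\in\alpha$. Put
$$n_\alpha:=\|\p_\alpha\|,\qquad u_\alpha:=\|\p_\alpha\|_U\le n_\alpha.$$
Every $Q$ is at distance at least $\sigma^{-36}$ from the remaining $Q_a$ outside its own cube. So (A) gives, for $0\le\theta_\alpha\le1$,
\begin{equation}\label{orth}
\sum_{\alpha\ne\alpha'}|(\p_\alpha,\p_{\alpha'})|\lesssim\sigma^8,\qquad
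\Big\|\sum_\alpha\theta_\alpha\p_\alpha\Big\|_U\le\max_\alpha\theta_\alpha u_\alpha+O(\sigma^{10}).
\end{equation}
In particular $\sum n_\alpha^2\lesssim1$.

\emph{Step 3: the defect controls the clusters.} Let $\tau\ge\sigma$. The function $\v+\p_0+\sum\min(1,\tau/u_\alpha)\p_\alpha$ has $U$-norm at most $\tau(1+O(\sigma))$. Dividing it by $1+O(\sigma)$ gives a competitor for $\delta_\tau(J)$. Hence
\begin{equation}\label{upper}
\delta_\tau(J)\le\sum_\alpha n_\alpha^2(1-\tau/u_\alpha)_+^2+O(\sigma).
\end{equation}

Now let $\v'$ satisfy $\|\v'\|_{U(J')}\le\tau$ on each interval $J'$ of length $\sigma^{50}$ in the partition of $J$. In bounding $\|\f-\v'\|$ from below we may assume $\|\v'\|\lesssim1$. Fix a cubic $Q_\alpha\in\alpha$. The function $\p_\alpha e(-Q_\alpha)$ differs from its averages on the intervals $J'$ by $O(\sigma^{10}\sum_{Q_a\in\alpha}|\c_a|)$. Therefore
$$|(\v',\p_\alpha)|\le\tau n_\alpha+O\Big(\sigma^{10}\sum_{Q_a\in\alpha}|\c_a|\Big).$$
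Take $\w=\sum\theta_\alpha\p_\alpha$ with $\theta_\alpha=(1-\tau/n_\alpha)_+$. By \eqref{kkt} and \eqref{orth},
\begin{align*}
\|\f-\v'\|^2&\ge2\operatorname{Re}(\f-\v',\w)-\|\w\|^2\\
&\ge\sum_\alpha(2\theta_\alpha n_\alpha^2-2\tau\theta_\alpha n_\alpha-\theta_\alpha^2n_\alpha^2)-O(\sigma)
=\sum_\alpha n_\alpha^2(1-\tau/n_\alpha)_+^2-O(\sigma).
\end{align*}
This is a lower bound for $\sum_{J'}|J'|\delta_\tau(J')$. Subtract \eqref{upper}. The contribution of each $\alpha$ is nonnegative, and for $\tau\in[n_\alpha/2,3n_\alpha/4]$ it is $\gtrsim n_\alpha(n_\alpha-u_\alpha)$. Integrating in $\tau$ gives
\begin{equation}\label{clusters}
\sum_{n_\alpha\ge2\sigma}(n_\alpha^2-u_\alpha^2)\lesssim\dd_\sigma(J)+\sigma\log(1/\sigma).
\end{equation}

\emph{Step 4: the operator.} Let $\p=\sum_{n_\alpha\ge2\sigma}\p_\alpha$. By \eqref{orth}, $\|\f-\p\|_U\lesssim\sigma$. Lemma \ref{unif} allows us to replace $\f$ by $\p$, with an error that we put into $\mathcal R$.

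Suppose that $Q_a$ and $Q_b$ lie in different cubes. The coefficient of $t$ in $Q_a(x-t)+Q_b(x+t)+\lambda t^2$ is $(Q_b-Q_a)'(x)$, which does not depend on $\lambda$. By (A), it has modulus at least $\sigma^{-18}$ outside a set of $x$ of measure $O(\sigma^9)$. Applying (A) in $t$ gives
$$\int_J\sup_\lambda|T_\Psi^\lambda(e(Q_a),e(Q_b))|\lesssim\sigma^6.$$
So all cross terms between clusters contribute $O(\sigma^2)$ to $\int\mathcal R$.

Finally, write $\p_\alpha=\mathbf m\,e(Q)+\mathbf r$ with $|\mathbf m|=u_\alpha$ and $\|\mathbf r\|^2=n_\alpha^2-u_\alpha^2$. Since $\Psi$ is odd, \eqref{cubic} gives $T_\Psi^\lambda(e(Q),e(Q))=0$ for every $\lambda$. By Cauchy--Schwarz, the diagonal term of the cluster $\alpha$ is then $O(n_\alpha(n_\alpha^2-u_\alpha^2)^{1/2})$, uniformly in $x$ and $\lambda$. Sum over $\alpha$, using Cauchy--Schwarz and \eqref{clusters}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
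Put $R=\mu^{-1/200}$. Multiply $\psi_k$ by a smooth even cutoff that equals $1$ for $|t|\le R2^{-k-1}$ and vanishes for $|t|\geq R2^{-k}$. On $E'$ this changes $T_k^\lambda$ by $O(1/R)$. By Lemma \ref{struct}, the total error is $O(n^2/R)$.

For each $I$ with $E_I\ne\emptyset$, choose $\hat I\supseteq(2R+1)I$ with $|\hat I|\approx R|I|$ in one of the three usual shifted dyadic grids. Each $\hat I$ arises from $O(R)$ intervals $I$. Rescale $\hat I$ to $[0,1]$. The truncated kernel becomes $O(R^2)$ times an admissible $\Psi$. Moreover $\langle|\f|^2\rangle_{\hat I}\lesssim1$, and $\mass_{\hat I}(E_I)\le2\mu$ by \eqref{mass}.

Let $i(I)$ be the least $i\ge1$ with $\dd_{\mu^i}(\hat I)>R^{-6}$, and put $i(I)=\infty$ if there is none. By \eqref{defect},
$$\sum_{i(I)=i}|\hat I|\lesssim R^7i^2n^2\qquad(i<\infty).$$
If $i(I)=1$, Lemma \ref{low} bounds the contribution of $I$ by $O(R^2\mu^{1/16}|\hat I|)$. If $i(I)=i>1$, Lemma \ref{stable} with $\sigma=\mu^{i-1}$ bounds it by
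$$O\big(R^{-1}|E_I|+R^2\mu^{(i-1)/17}|\hat I|\big).$$
If $i(I)=\infty$, we let $\sigma\to0$ and only the first term remains. The total is $O(n^2R^{-1}+n^2R^9\mu^{1/17})$, which is $O(n^2\mu^{1/200})$.
\end{proof}

We turn to Proposition \ref{tree}. For a bounded, compactly supported function $h$, consider the kernels
$$W_{01}(u_0,u_1)=f_\T(u_0-u_1),\quad W_{12}(u_1,u_2)=g_\T(u_1-u_2),\quad W_{20}(u_2,u_0)=h\big(\tfrac{u_0-u_2}2\big).$$
Given $s>0$, $z\in\R^3$ and $\kappa\in(0,\infty)^3$, let $d\nu_i=\gamma_{\kappa_is}(u_i-z_i)\,du_i$. We view $W_{ii'}$ as an operator from $L^2(\nu_{i'})$ to $L^2(\nu_i)$, and put $W_{i'i}:=W_{ii'}^*$.

The scalar quantities below are unchanged when a constant is added to all the $z_i$. They are thus functions of $s$ and of
$$\xi=\tfrac{z_0-z_2}2,\qquad\zeta=z_1-\tfrac{z_0+z_2}2.$$
Writing $\partial_i=\partial/\partial z_i$, we have
\begin{equation}\label{coord}
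\partial_0=\tfrac12(\partial_\xi-\partial_\zeta),\qquad\partial_1=\partial_\zeta,\qquad\partial_2=-\tfrac12(\partial_\xi+\partial_\zeta).
\end{equation}
After differentiating, we always evaluate at $z=(\xi,0,-\xi)$, where $\zeta=0$.

For $\kappa=(1,1,1)$, a change of variables gives
$$\Phi:=\int W_{01}W_{12}W_{20}\,d\nu_0d\nu_1d\nu_2=\iint f_\T(x-t)g_\T(x+t)h(x)\gamma_{s/2}(x-\xi)\gamma_{3s/2}(t-\zeta)\,dt\,dx .$$
Set $\omega:=s^{3/2}\partial_0\partial_1\partial_2\Phi$. By \eqref{coord} and the definition of $\psi_k$,
\begin{equation}\label{repr}
\Big|\int T_k^0(f_\T,g_\T)\,h\Big|\lesssim\int_{s_{k+1}}^{s_k}\!\int|\omega|\,d\xi\,\frac{ds}s .
\end{equation}

For $m\ge0$ define the thresholds and their product by
$$t_{01}=t_{12}=2^{-m},\qquad t_{20}=\mu^{1/4}2^{-m/2},\qquad\tau_m=\mu^{1/4}2^{-5m/2}.$$
Put $t_{i'i}=t_{ii'}$ and $V_{ii'}=W_{ii'}/t_{ii'}$. Let $\phi(x)=x-\log(1+x)$. For $\{i,i',i''\}=\{0,1,2\}$, take $\kappa_i=1$ and $\kappa_{i'}=\kappa_{i''}=2$, and set
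$$G_i:=\tr\phi(V_{ii'}V_{ii'}^*+V_{ii''}V_{ii''}^*),\qquad G_{ii'}:=\tr\phi(V_{ii'}V_{ii'}^*).$$
With a large absolute constant $C_1$, put $\E_m:=\sum_iG_i+C_1\sum_{i\ne i'}G_{ii'}$.

\begin{lemma}\label{energy}
There are functions $\Y_m(\xi,s)$ such that $\mathcal D_m:=s(\partial_\xi\Y_m-\partial_s\E_m)$ is nonnegative and the following hold.
\begin{enumerate}
\item[(a)] Suppose that at $(\xi,s)$, with $\kappa=(2,2,2)$, the operator norms satisfy $\|W_{01}\|,\|W_{12}\|\lesssim1$ and $\|W_{20}\|\lesssim\mu^{1/4}$. Then $|\omega|\lesssim\sum_m\tau_m\mathcal D_m$.
\item[(b)] With $\kappa=(4,4,4)$ on the right,
$$\sum_m\tau_m\big(\E_m+\sqrt s\,|\Y_m|\big)\lesssim\mu^{1/4}\Big(\|W_{01}\|_{S^{5/2}}^{5/2}+\|W_{12}\|_{S^{5/2}}^{5/2}+\mu^{-1}\|W_{20}\|_{S^4}^4\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The second derivative of $\tr\phi$ at a positive trace class operator $Z$, in a self-adjoint direction $X$, is
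$$\He_Z(X)=\|(1+Z)^{-1/2}X(1+Z)^{-1/2}\|_{S^2}^2.$$
It decreases as $Z$ increases.

Consider the index $0$; the other two are treated in the same way. Let $\mathsf M=(V_{01},V_{02})$ be the row operator, so that
$$G_0=\tr\phi(\mathsf M\mathsf M^*)=\tr\phi(\mathsf M^*\mathsf M).$$
For fixed $\nu_1,\nu_2$, the operator $\mathsf M^*\mathsf M$ is linear in $\nu_0$. For fixed $\nu_0$, the operator $\mathsf M\mathsf M^*$ is a term linear in $\nu_1$ plus a term linear in $\nu_2$. Put
$$\H_0=\He_{\mathsf M^*\mathsf M}(\partial_0(\mathsf M^*\mathsf M)),\qquad\H_i=\He_{\mathsf M\mathsf M^*}(\partial_i(\mathsf M\mathsf M^*))\quad(i=1,2).$$
The heat equation, the chain rule and Cauchy--Schwarz give
$$2\partial_sG_0=\sum_i\kappa_i(\partial_i^2G_0-\H_i),\qquad|\partial_1\partial_2G_0|\le\H_1+\H_2 .$$
By \eqref{coord}, the operator $\sum\kappa_i\partial_i^2$ is a constant multiple of $\partial_1\partial_2$ plus $\partial_\xi$ composed with a first order operator. Hence
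$$2\partial_sG_0\le-\H_0+C(\H_1+\H_2)+\partial_\xi Y,$$
where $Y$ is a linear combination of the $\partial_iG_0$.

The same computation applies to $G_{01}$, for which $\partial_1\partial_2G_{01}=0$. Since $V_{01}V_{01}^*\le\mathsf M\mathsf M^*$, it gives $2\partial_sG_{01}\le-\H_1+\partial_\xi Y'$. Likewise $2\partial_sG_{02}\le-\H_2+\partial_\xi Y''$. For $C_1\geq C$ we conclude that $\mathcal D_m\gtrsim s\H_0$, and similarly for the other two indices. Here $\Y_m$ is a linear combination of first derivatives of the $G$'s.

(a) In this part the operators $V_{ii'}$ are taken with $\kappa=(2,2,2)$. Define the bounded multipliers
$$\beta_i(u_i):=\frac{\sqrt s\,\partial_i\gamma_s(u_i-z_i)}{\gamma_{2s}(u_i-z_i)}.$$
Then $\omega=\tr(\beta_0W_{01}\beta_1W_{12}\beta_2W_{20})$. Since $\gamma_s\le\sqrt2\,\gamma_{2s}$, the operator $\mathsf M^*\mathsf M$ above is at most $3\operatorname{diag}(V_{01}^*V_{01},V_{20}V_{20}^*)$. An off-diagonal block of $\sqrt s\,\partial_0(\mathsf M^*\mathsf M)$ is $V_{20}\beta_0V_{01}$. Consequently
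\begin{equation}\label{diss}
\big\|(1+V_{20}V_{20}^*)^{-1/2}\,V_{20}\beta_0V_{01}\,(1+V_{01}^*V_{01})^{-1/2}\big\|_{S^2}^2\lesssim\mathcal D_m,
\end{equation}
and the same holds after cyclic permutation of the indices.

Split the singular value decomposition of each $W$ into pieces indexed by $m\ge0$. The $m$-th piece has the singular values between the $(m+1)$-st and the $m$-th threshold, and the piece $m=0$ also takes all larger ones. Expand the trace. Group the terms by the least index $m$ that occurs and by the first factor in which it occurs. Each group has the form
$$\tau_m\tr(\beta_0V'_{01}\beta_1V'_{12}\beta_2V'_{20}),$$
where each $V'$ is a part of $V$ with singular values $O(1)$. One of the factors, say $V'_{12}$, has all its nonzero singular values at least $\frac12$.

Write $V'_{12}=V'_{12}XV'_{12}$ with $\|X\|\le2$. The trace is then
$$\lesssim\|V'_{01}\beta_1V'_{12}\|_{S^2}\,\|V'_{12}\beta_2V'_{20}\|_{S^2}\lesssim\mathcal D_m,$$
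by \eqref{diss}. This proves (a).

(b) Singular values increase when the measures increase, and $\phi(Cx)\le C^2\phi(x)$ for $C\geq1$. Also $\mathsf M^*\mathsf M$ is at most twice its block diagonal part. So every $G$ is $\lesssim\sum\tr\phi(V^*V)$, where the sum is over $V_{01},V_{12},V_{20}$ with $\kappa=(4,4,4)$.

The same bound holds for $\sqrt s\,|\partial_iG|$. To see this, write $G=\tr\phi(Z)$ with $Z$ affine in $\nu_i$. Let $Z'$ be obtained from $Z$ by taking $\kappa_i=4$. Then $\pm\sqrt s\,\partial_iZ\le CZ'$, and convexity gives $\tr(\phi'(Z)Z')\le\tr\phi(Z+Z')$.

It remains to sum over $m$. Since $\phi(x)\le\min(x,x^2)$, for $x>0$ we have
$$\sum_m2^{-5m/2}\phi(4^mx^2)\lesssim x^{5/2},\qquad\sum_m2^{-5m/2}\phi(2^m\mu^{-1/2}x^2)\lesssim\mu^{-1}x^4 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
\emph{Step 1: reductions.} Let $x\in E_\T$ and $k_0=\min K_\T(x)$. By Lemma \ref{struct}(b), replacing $\lambda(x)$ by $\ell_\T(x)$ costs $O(\sum_{k\ge k_0}\mu4^{k_0-k})=O(\mu)$. By \eqref{trim}, replacing $\f$ by $\one_{I_\T}\f$ also costs $O(\mu)$. By \eqref{gauge} and duality, it remains to bound
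$$\sum_k\Big|\int T_k^0(f_\T,g_\T)\,h_k\Big|,\qquad h_k(x)=h(x)\one_{k\in K_\T(x)},\quad|h|\le1 .$$
Only scales $2^{-k}\le|I_\T|$ occur. The function $h_k$ is supported in $\{\varrho\le2^{-k}\}$. By Lemma \ref{struct}(b) and \eqref{mass},
\begin{equation}\label{hk}
\sum_k\|h_{k+1}-h_k\|_1\le2|E_\T|,\qquad\langle|h_k|\rangle_I\lesssim\mu\quad\text{if }|I|=2^{-k}.
\end{equation}
We apply \eqref{repr} with $h=h_k$, and we write $\omega^k,\E_m^k,\Y_m^k$ for the corresponding functions. For $s\approx s_k$, \eqref{hk} and Schur's test give
\begin{equation}\label{Wh}
\|W_{20}\|\lesssim\mu,\qquad\|W_{20}\|_{S^2}^2\lesssim\mu,\qquad\|W_{20}\|_{S^4}^4\lesssim\mu^3 .
\end{equation}

\emph{Step 2: the functions at and below the bottom of the tree.} Let
$$m_\T(\xi):=\sup_{\rho\ge\varrho(\xi)}\langle|\f_\T^\sharp|^2\rangle_{[\xi-\rho,\xi+\rho]}\lesssim\min\big(1,M(|\f^\sharp_\T|^2)(\xi)\big).$$
We claim that for $\sqrt s\le\varrho(\xi)$ and $\kappa=(4,4,4)$,
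\begin{equation}\label{bottom}
\|W_{01}\|_{S^{5/2}}^2+\|W_{12}\|_{S^{5/2}}^2\lesssim\frac{\varrho(\xi)^2}{s}\,\big(m_\T(\xi)+\mu^2\big).
\end{equation}
Put $L=\varrho(\xi)/\sqrt s$, and write $W_{01}=W^\sharp+W^\flat$ according to $\f_\T=\f_\T^\sharp+\f_\T^\flat$. Then $\|W^\sharp\|_{S^2}^2\lesssim Lm_\T(\xi)$, and $\|W^\flat\|_{S^2}^2\lesssim L$ by \eqref{avg}.

The part of $W^\flat$ coming from $J\in\mathcal J_\T$ is a convolution operator between two Gaussian multipliers. Its kernel vanishes unless $|u_0-z_0|$ or $|u_1-z_1|$ is at least $\dist(\xi,J)/2$. By \eqref{flat}, its norm is
$$O\big(\mu^5|J|\,s^{-1/2}e^{-c\dist(\xi,J)^2/s}\big).$$
Since $|J|\le\varrho(\xi)+\dist(\xi,J)$, summing over $J$ gives $\|W^\flat\|\lesssim\mu^5L$. Now use $\|W^\flat\|_{S^{5/2}}^2\le\|W^\flat\|^{2/5}\|W^\flat\|_{S^2}^{8/5}$. The same argument applies to $W_{12}$, and \eqref{bottom} follows.

\emph{Step 3: telescoping.} Let $\chi_k=\chi(2^k\varrho)$, where $\chi$ is a Lipschitz cutoff equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. Let $s\in[s_{k+1},s_k]$.

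Where $\chi_k\ne1$, we have $\dist(\xi,\operatorname{supp}h_k)\ge\varrho(\xi)/2$. Hence $\|W_{20}\|_{S^2}\lesssim\mu^{1/2}e^{-c\varrho^2/s}$. H\"older's inequality with Schatten exponents $(\frac52,\frac52,5)$ and \eqref{bottom} give
\begin{equation}\label{outside}
(1-\chi_k)|\omega^k|\lesssim\mu^{1/2}(m_\T+\mu^2)\,\one_{\varrho\ge2^{-k}}\,(2^k\varrho)^{-2}.
\end{equation}

Where $\chi_k\ne0$, Lemma \ref{energy}(a) applies, by \eqref{avg} and \eqref{Wh}. Integrate in $s$, integrate by parts in $\xi$, and sum by parts over the $k$ with $2^{-k}\le|I_\T|$. The energy at the top scale has a favorable sign, and $\chi_k=0$ for large $k$. We obtain
\begin{align*}
\sum_k\int_{s_{k+1}}^{s_k}\!\int\chi_k|\omega^k|\,d\xi\frac{ds}s\lesssim\sum_{k,m}\tau_m\bigg(&\int|\chi_k-\chi_{k+1}|\,\E_m^k(\xi,s_{k+1})\,d\xi\\
&+\int_{s_{k+1}}^{s_k}\!\int|\chi_k'|\,|\Y_m^k|\,d\xi\,ds\\
&+\int\chi_{k+1}\,|\E_m^k-\E_m^{k+1}|(\xi,s_{k+1})\,d\xi\bigg).
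\end{align*}
The first two integrands are supported where $2^{-k}\le\varrho\le4\cdot2^{-k}$. There Lemma \ref{energy}(b), \eqref{Wh} and \eqref{bottom} bound the sum over $m$ by $O(\mu^{1/4}(m_\T+\mu^2))$. These two terms and \eqref{outside} therefore contribute
$$\lesssim\mu^{1/4}\int\frac{m_\T(\xi)+\mu^2}{(1+\dist(\xi,I_\T)/|I_\T|)^2}\,d\xi\lesssim\mu^{1/4}\big(\mu^2|I_\T|+n\|\f^\sharp_\T\|_2^2\big).$$
In the last step we integrated the weak type $(1,1)$ inequality for $M$ over the heights between $\mu^2$ and $O(1)$.

\emph{Step 4: the jumps of $h_k$.} Move $h$ along the segment from $h_k$ to $h_{k+1}$. Only the $G$'s containing $V=V_{02}$ or $V=V_{20}$ change. Write such a $G$ as $\tr\phi(\mathsf M\mathsf M^*)$, where $\mathsf M$ is a row operator with values in $L^2(\nu_i)$ and $V$ is one of its entries. Its derivative along the segment is $2\operatorname{Re}\tr(\dot V^*\phi'(\mathsf M\mathsf M^*)V)$.

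We have $\phi'(\mathsf M\mathsf M^*)=\mathsf M\cdot\mathsf M^*(1+\mathsf M\mathsf M^*)^{-1}$, and the second factor is a contraction. So the kernel of $\phi'(\mathsf M\mathsf M^*)V$ at $(u,u')$ is at most
$$\|\mathsf M(u,\cdot)\|_2\,\|V(\cdot,u')\|_2\lesssim2^m\Big(1+\frac{|u-z_i|}{\sqrt s}\Big)\cdot\mu^{1/4}2^{m/2}.$$
Here we used \eqref{hk}, and \eqref{avg} at points where $\chi_{k+1}(\xi)\ne0$. The kernel of $\dot V$ is that of $h_{k+1}-h_k$ multiplied by $\mu^{-1/4}2^{m/2}$. Integrating against the Gaussians and then in $\xi$ gives
$$\tau_m\int\chi_{k+1}|\E_m^k-\E_m^{k+1}|\,d\xi\lesssim\mu^{1/4}2^{-m/2}\|h_{k+1}-h_k\|_1 .$$
By \eqref{hk}, the sum over $k$ and $m$ is $O(\mu^{1/4}|E_\T|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bessel}]
The function $P_\T:=e(Q_\T)\f_\T^\sharp$ is an orthogonal projection of $\f$. Hence $X:=\sum_\T\|P_\T\|_2^2$ satisfies
$$X^2=\Big|\Big(\f,\sum_\T P_\T\Big)\Big|^2\lesssim X+\sum_{\T\ne\T'}|(P_\T,P_{\T'})| .$$
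Only pairs with nested intervals contribute, say $I_{\T'}\subseteq I_\T$. Partition $I_{\T'}$ by the common refinement of $\mathcal J_\T$ and $\mathcal J_{\T'}$, and write $d_J=d_J(\ell_\T,\ell_{\T'})$.

On each interval $J$ of this partition, $P_\T\cdot\overline{P_{\T'}}$ is a combination of phases $e(Q_\T-Q_{\T'}+\text{linear})$. Its coefficients have $\ell^1$ norm $O(\mu^{-20})$. By (A), its integral over $J$ is
$$O\big(\mu^{-20}|J|\min(1,d_J^{-1/3})\big).$$
We distinguish three cases.
\begin{itemize}
\item If $|J|\ge\Delta^{-1/6}|I_{\T'}|$, then $d_J\gtrsim\Delta^{1/2}$, by \eqref{dist} and Lemma \ref{struct}(c).
\item If $J$ is smaller and $9J\subseteq I_{\T'}$, then $9J$ contains an interval of $\T$ or of $\T'$. So $d_J\gtrsim\Delta$, by the same two results.
\item The remaining $J$ lie within $O(\Delta^{-1/6}|I_{\T'}|)$ of the endpoints of $I_{\T'}$.
\end{itemize}
Thus $|(P_\T,P_{\T'})|\lesssim\mu^{-20}\Delta^{-1/6}|I_{\T'}|=\mu^5|I_{\T'}|$. By Lemma \ref{struct}(a), the sum over all pairs is $O(\mu)$. Therefore $X\lesssim1$.
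\end{proof}

This completes the proof of Theorem \ref{L2}.

\subsection{The general case}

Let $|f|\le\one_F$ and $|g|\le\one_G$, where $F$ and $G$ have finite positive measure. Let $E$ be as in Section 3, and put
$$E':=E\setminus\Big(\Omega\cup\Big\{M\Big(\frac{\one_F}{|F|}+\frac{\one_G}{|G|}\Big)>100\Big\}\Big).$$
Then $|E'|\ge|E|/2$. Applying Theorem \ref{L2} to $f/|F|^{1/2}$ and $g/|G|^{1/2}$ gives
\begin{equation}\label{gain}
\|T_n(f,g)\|_{L^1(E')}\lesssim2^{-cn}|F|^{1/2}|G|^{1/2}.
\end{equation}

We also need a crude bound at other exponents. Let $x\in E'$ with $K_n(x)\ne\emptyset$, let $\ell=\ell^x$, and choose $Q$ with $Q''=-\ell$. Every $k\in K_n(x)$ satisfies $2^{-k}\le|I_\ell|$ and $|\lambda(x)-\ell(x)|\le4^k$. Arguing as in Step 1 above, we find
$$|T_n(f,g)(x)|\lesssim H_*\big(\one_{3I_\ell}e(-Q)f,\ \one_{3I_\ell}e(-Q)g\big)(x)+\M(f,g)(x).$$
Among the lines whose tops meet $E'$, the intervals $3I_\ell$ have overlap at most $100\cdot8^n$. Indeed, given $y$, take the shortest such $I_\ell$ with $y\in3I_\ell$. A point of $E'\cap I_\ell$ lies in $9I_{\ell'}$ for all the other such lines $\ell'$ with $y\in3I_{\ell'}$, and this point is not in $\Omega$.

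By (B) and H\"older's inequality for the sum over $\ell$, we obtain
\begin{equation}\label{loss}
\|T_n(f,g)\|_{L^{r_1}(E')}\lesssim2^{3n/r_1}|F|^{1/p_1}|G|^{1/q_1}
\end{equation}
whenever $1<p_1,q_1<\infty$ and $\frac1{r_1}=\frac1{p_1}+\frac1{q_1}<\frac32$.

Put $\eta=c/8$ and $\epsilon_0=\eta/4$. Given $p,q$ as in \eqref{range}, let $\theta=(1-\eta)\min(1,\frac1r)$, and define $p_1,q_1$ by
$$\Big(\frac1p,\frac1q\Big)=\theta\Big(\frac12,\frac12\Big)+(1-\theta)\Big(\frac1{p_1},\frac1{q_1}\Big).$$
We have $1-\theta\ge\eta$ and
$$\frac\eta r\le\frac1r-\theta\le\frac{5\eta}4\min\Big(1,\frac1r\Big).$$
These inequalities and \eqref{range} imply
$$0<\frac1{p_1},\frac1{q_1}<1,\qquad\frac1{r_1}\le\frac54,\qquad\frac{3(1-\theta)}{r_1}=3\Big(\frac1r-\theta\Big)<c\,\theta .$$

Since $|E'|\le1$, both \eqref{gain} and \eqref{loss} bound the $L^{1/2}(E')$ quasinorm of $T_n(f,g)$. Their geometric mean with weights $\theta$ and $1-\theta$ decays exponentially in $n$. Summing, we get
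$$\|T(f,g)\|_{L^{1/2}(E')}\lesssim_{p,q}|F|^{1/p}|G|^{1/q}.$$
The class of operators $T$ is invariant under dilation by powers of two. We may therefore apply this estimate, after rescaling, to any bounded subset $E$ of a level set of $|T(f,g)|$. This shows that $T$ is of restricted weak type $(p,q,r)$. The set \eqref{range} is open, so (C) gives \eqref{main}, and with it i).

For $f,g\in C_c^\infty$ the convergence in ii) holds at every point, uniformly in $\lambda$, because $e(\lambda t^2)/t$ is odd. The general case of ii) follows from \eqref{main} by density. \qed

\section{Remarks}

1) The general idea of pairing two decompositions follows \cite{Lie12}. There a mass decomposition is combined with a decomposition depending on the function. On each interval of the latter, the tree operators are frozen to modulated constants, and separation of the frequencies then costs only a logarithm, through Zygmund's inequality. Two steps of our proof loosely resemble this pattern.
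\begin{itemize}
\item For the trees, the functions are frozen on the intervals of $\mathcal J_\T$ to a few cubic phases. Proposition \ref{bessel} plays a role comparable to that of Zygmund's inequality.
\item For the residual sites, the decay in the mass given by Lemma \ref{low} holds at one scale only and cannot be summed. By \eqref{defect} it is needed only on a family of intervals whose packing constant grows logarithmically in the required accuracy. On all other intervals the pair $(f,g)$ behaves like a sum of well separated cubic phases, and the oddness of the kernel makes the operator small.
\end{itemize}

2) Several other ideas are borrowed. The mass of a tile, the counting argument that separates trees, and the trimming of logarithmically many scales are due to Fefferman \cite{Fef}. Tiles indexed by lines appear in \cite{Lie09}. Projection onto a few frequencies on stopping intervals is the device of \cite{NOT}. Step 1 of Lemma \ref{stable} is a penalized approximation of the kind used in \cite{CDS,Gow}.

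The embedding of the bilinear Hilbert transform into a triangular form is described in \cite{KTZ}. The idea behind Lemma \ref{energy} is taken from the work on the triangular Hilbert transform in \cite{O1}: a trace functional, corrected by single-edge terms, is monotone under the heat flow, and its dissipation controls the form. We need different exponents and a localized version, so we have proved the lemma in full. No result of \cite{O1} is assumed.

3) Two questions remain. The first is whether \eqref{main} holds in the whole range known for $a\notin\{1,2\}$. Our restriction comes from balancing the small gain in \eqref{gain} against the loss in \eqref{loss}.

The second is the case $a=1$. For $a=2$, the identity in the proof of Lemma \ref{low} forces a resonant function $\lambda(\cdot)$ to follow a line. For $a=1$, the same computation gives only the additive relation $\lambda_0-\lambda_a-\lambda_b+\lambda_{ab}=O(1)$. This relation is also satisfied by functions that are linear on Bohr sets, so the tiles used here do not describe all the resonances.

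\end{document}
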